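# Amenable groups and bicombings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an amenable group of isometries of a proper metric space with a conical geodesic bicombing fixes a point at infinity or preserves a finite-dimensional normed flat. The bicombing need not be equivariant. If a group acts properly and cocompactly on such a space, then its amenable subgroups are virtually abelian. Furthermore, we prove that every amenable automatic group is virtually abelian.

## 1 Introduction

Let $X$ be a proper CAT(0) space. By a theorem of S. Adams and W. Ballmann, every amenable group of isometries of $X$ fixes a point at infinity or preserves a Euclidean flat, and amenable subgroups of CAT(0) groups are virtually abelian, cf. [AB]. In this article we determine what amenability forces under two other forms of non-positive curvature, both expressed by a preferred system of paths: conical geodesic bicombings and automatic structures.

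A *conical geodesic bicombing* on a metric space $(X,d)$ selects for all $x,y\in X$ a constant speed geodesic $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$ in such a way that
$$d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y'),$$
cf. [DL1]. Busemann spaces, injective metric spaces and convex subsets of normed spaces are examples. A *flat* is a subset isometric to a finite-dimensional normed space, possibly a point. We say that a group $\Gamma$ *fixes a point at infinity* if there is a geodesic ray $c$ with $\sup_t d(gc(t),c(t))<\infty$ for each $g\in\Gamma$.

In [Ba1], G. Basso obtained fixed points for semigroups that preserve a conical geodesic bicombing and satisfy a compactness or recurrence condition, and he discussed how restrictive it is to require that the bicombing be preserved. For amenable groups and proper spaces, our first result needs none of these assumptions.

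**Theorem 1.1.** *Let $X$ be a proper metric space that admits a conical geodesic bicombing, and let $\Gamma$ be an amenable locally compact group acting continuously on $X$ by isometries. Then $\Gamma$ fixes a point at infinity, or $\Gamma$ preserves a flat and acts on it cocompactly.*

Properness cannot be omitted: [Ba1, Section 2] contains a bounded complete Busemann space with a fixed point free isometry. For a single isometry, A. Karlsson found a substitute for a fixed point that is valid without properness, cf. [K].

The first step of the proof is that an amenable group always preserves *some* conical geodesic bicombing, see Theorem 2.1. Equivariant bicombings were known for injective and for compact spaces, cf. [L, Ba2]. The second step borrows from [AB] the idea of averaging convex functions on a minimal convex set. The splitting theorems used in the CAT(0) case have no counterpart here, and we construct the flat as a section of an affine map instead.

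**Theorem 1.2.** *Let $G$ be a discrete group acting properly and cocompactly by isometries on a proper metric space that admits a conical geodesic bicombing. Then every amenable subgroup of $G$ is finitely generated and virtually abelian, and it acts cocompactly on a flat.*

This applies to groups acting geometrically on Busemann spaces and to Helly groups, in particular to Garside groups, cf. [CCGHO, HO]. The closest earlier results beyond CAT(0) that we know of are the flat torus theorem of D. Descombes and U. Lang for equivariant consistent bicombings, cf. [DL2], and the theorem of M. Valiunas that soluble subgroups of Helly groups are virtually abelian, cf. [V].

The notion of a bicombing comes from the theory of automatic groups, cf. [E]. There the preferred paths satisfy no convexity condition. They merely fellow travel, but they are recognized by a finite automaton. Our third result shows that this is enough.

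**Theorem 1.3.** *Every amenable automatic group is virtually abelian.*

Since finitely generated virtually abelian groups are automatic, this classifies the amenable automatic groups. The nilpotent case is in [E, Chapter 8]. Polycyclic groups were treated by S. Gersten and H. Short in the biautomatic case and by A. Harkins in the automatic case, cf. [GS, Ha]. To our knowledge the question was open even for soluble groups; see [R] for a survey. The proof uses central loops of the automaton, which go back to W. Neumann and M. Shapiro and to L. Mosher, cf. [NS, M]. We combine them with the mass transport principle, cf. [BLPS], for an invariant mean.

The article is organized as follows. Section 2 provides equivariant barycenter maps and Section 3 provides invariant flats. Section 4, which is independent of these two, concerns normal forms in automatic groups. The main results are proved in Section 5.

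## 2 Existence of equivariant barycenter maps

### 2.1 Prerequisite material

Let $X$ be a proper metric space. We write $P_1(X)$ for the Radon probability measures with finite first moment, equipped with the Wasserstein distance $W^1$. The finitely supported measures are dense in $P_1(X)$. A *contracting barycenter map* is a 1-Lipschitz map $\beta\colon P_1(X)\to X$ with $\beta(\delta_x)=x$ for all $x$. Such a map satisfies
$$d(\beta(\mu),z)\le\int d(x,z)\,d\mu(x)\qquad\text{for all }z\in X,\tag{2.1}$$
and $\sigma_{xy}(t):=\beta((1-t)\delta_x+t\delta_y)$ is a conical geodesic bicombing.

Conversely, every complete metric space with a conical geodesic bicombing admits a contracting barycenter map. Indeed, the bicombing can be made reversible, cf. [BM], and then the construction of Es-Sahib, Heinich and Navas applies, cf. [Ba1, Section 3].

We use the following standard properties of an amenable locally compact group $\Gamma$.

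- Every continuous affine action of $\Gamma$ on a non-empty compact convex subset of a locally convex space has a fixed point. Hence every continuous action on a non-empty compact space preserves a Radon probability measure.
- (Reiter's condition) For each finite $S\subset\Gamma$ and $\varepsilon>0$ there is a compactly supported probability measure $m$ on $\Gamma$ with $\|s_*m-m\|\le\varepsilon$ in total variation for all $s\in S$.

### 2.2 Averaging barycenter maps

**Theorem 2.1.** *Let $X$ and $\Gamma$ be as in Theorem 1.1. Then there is a contracting barycenter map $\beta$ on $X$ with $\beta(g_*\mu)=g\beta(\mu)$ for all $g\in\Gamma$ and $\mu\in P_1(X)$.*

*Proof.* Let $\mathcal B$ be the set of all contracting barycenter maps, with the topology of pointwise convergence. Fix $o\in X$. Each point $\beta(\mu)$ lies in the compact ball of radius $W^1(\mu,\delta_o)$ about $o$, so $\mathcal B$ is compact. It is non-empty, and $\Gamma$ acts on it by $(g\beta)(\mu):=g\beta(g^{-1}_*\mu)$. This action is continuous, because the elements of $\mathcal B$ are 1-Lipschitz and $g\mapsto g_*\mu$ is continuous.

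Let $\nu$ be an invariant probability measure on $\mathcal B$. We denote by $\nu[\mu]$ the pushforward of $\nu$ under $\beta\mapsto\beta(\mu)$. Then
$$W^1(\nu[\mu],\nu[\mu'])\le W^1(\mu,\mu'),\qquad \nu[\delta_x]=\delta_x,\qquad \nu[g_*\mu]=g_*\nu[\mu].$$
Hence $(\Psi_\nu\beta)(\mu):=\beta(\nu[\mu])$ defines a continuous equivariant map $\Psi_\nu\colon\mathcal B\to\mathcal B$. Starting from any invariant $\nu_0$, we obtain invariant measures $\nu_{n+1}:=(\Psi_{\nu_n})_*\nu_n$.

Fix $\mu$. Let $D_n$ be the diameter of the support of $\nu_n[\mu]$, and let $e_n\le D_n$ be the expected distance of two independent points with law $\nu_n[\mu]$. Applying (2.1) twice, we get $d(\beta(\nu_n[\mu]),\beta'(\nu_n[\mu]))\le e_n$ for all $\beta,\beta'\in\mathcal B$. Thus $D_{n+1}\le e_n$.

All measures $\nu_n[\mu]$ are supported in one compact ball. Given $\varepsilon>0$, partition this ball into $k$ Borel sets of diameter at most $\varepsilon$. Two independent points lie in the same set with probability at least $1/k$. Therefore
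$$D_{n+1}\le D_n-(D_n-\varepsilon)/k\qquad\text{whenever }D_n\ge\varepsilon.$$
It follows that $D_n\to0$.

Choose $\beta_n$ in the support of $\nu_n$. This support is invariant, so $d((g\beta_n)(\mu),\beta_n(\mu))\le D_n\to0$ for all $g$ and $\mu$. Every cluster point of $(\beta_n)$ is therefore fixed by $\Gamma$. ∎

## 3 Existence of invariant flats

Throughout this section $X$ and $\Gamma$ are as in Theorem 1.1, the map $\beta$ is given by Theorem 2.1, and $\sigma$ is the associated bicombing. We fix $o\in X$. For $g\in\Gamma$ and finite $S\subset\Gamma$ we put
$$\tau(g):=\lim_{n\to\infty}\frac{d(o,g^no)}n,\qquad \Delta_S(x):=\max_{s\in S}d(x,sx).$$
The number $\tau(g)$ does not depend on $o$. On abelian subgroups $\tau$ is homogeneous and subadditive. The goal of this section is the following result.

**Theorem 3.1.** *Let $A\cong\mathbb Z^k$, $k\ge0$, be a central subgroup of $\Gamma$ such that $\tau$ extends to a norm on $A\otimes\mathbb R$. Suppose that there are a finite set $S\subset\Gamma$ and $D>0$ with*
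$$d(x,Ao)\le D\,(1+\Delta_S(x))\qquad\text{for all }x\in X.\tag{3.1}$$
*Then there are a finite-dimensional normed space $V$, a cocompact action of $\Gamma$ on $V$ by affine isometries, and an equivariant isometric embedding $V\to X$.*

We assume the hypotheses of Theorem 3.1 for the rest of the section.

### 3.1 Minimal convex sets

We call a closed set $Y\subset X$ *convex* if $\beta(P_1(Y))\subset Y$. A Lipschitz function $f\colon Y\to\mathbb R$ is *convex* if $f(\beta(\mu))\le\int f\,d\mu$ for all $\mu\in P_1(Y)$, and *affine* if equality always holds. It suffices to check these conditions for finitely supported $\mu$. Sublevel sets of convex functions are convex. Distance functions are convex by (2.1), and $\Delta_S$ is convex because $d(\beta(\mu),s\beta(\mu))\le W^1(\mu,s_*\mu)$.

**Lemma 3.2.** *There are a compactly supported probability measure $m$ on $\Gamma$ and a constant $C$ with the following property. If $m_x$ denotes the pushforward of $m$ under $g\mapsto gx$ and $Tx:=\beta(m_x)$, then*
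$$d(T^jx,Ao)\le2^{-j}d(x,Ao)+C\qquad\text{for all }x\in X,\ j\ge0.$$

*Proof.* Take $m$ from Reiter's condition for $S$ and $\varepsilon=1/(2D)$. Let $M$ be the maximum of $d(o,go)$ over $g\in\operatorname{spt}m\cup S\operatorname{spt}m$. Let $a\in A$ and $L:=d(x,ao)$. As $a$ is central, $m_x$ and $s_*m_x$ are supported within distance $L+M$ of $ao$ for all $s\in S$. Hence
$$d(Tx,sTx)\le W^1(m_x,s_*m_x)\le\varepsilon(L+M).$$
By (3.1) we get $d(Tx,Ao)\le\frac12d(x,Ao)+D+M/2$. Now iterate. ∎

The map $T$ preserves every invariant convex set. Translating by $A$, we see that every non-empty invariant convex set meets the compact ball of radius $C+1$ about $o$. By Zorn's lemma there is a minimal non-empty invariant convex set $Y$. After changing $o$ and $C$, we may assume that $o\in Y$.

### 3.2 Affine functions

Let $\mathcal L$ be the set of convex 1-Lipschitz functions on $Y$ that vanish at $o$. It is convex, and compact for locally uniform convergence. The group $\Gamma$ acts on it continuously and affinely by
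$$(g\cdot h)(x):=h(g^{-1}x)-h(g^{-1}o).$$
We say that a function $f$ *has character* $\chi$ if $\chi\colon\Gamma\to\mathbb R$ is a homomorphism and $f(gx)=f(x)+\chi(g)$ for all $g$ and $x$. Every fixed point in $\mathcal L$ has a character.

**Lemma 3.3.** *Every homomorphism $A\to\mathbb R$ is the restriction of the character of a convex Lipschitz function on $Y$.*

*Proof.* For $a\in A$, the functions
$$h_n(x):=\frac1n\sum_{j=1}^n\big(d(x,a^jo)-d(o,a^jo)\big)$$
lie in $\mathcal L$, and $h_n(ax)-h_n(x)=(d(x,o)-d(x,a^no))/n\to-\tau(a)$. So the compact convex set $\{h\in\mathcal L:h\circ a=h-\tau(a)\}$ is non-empty. It is invariant because $a$ is central, and hence it contains a fixed point. The character $\chi_a$ of this fixed point satisfies $\chi_a(a)=-\tau(a)$ and $|\chi_a|\le\tau$ on $A$.

It suffices to show that the restrictions $\chi_a|_A$ generate $\operatorname{Hom}(A,\mathbb R)$ as a convex cone. If not, there is a non-zero $v\in A\otimes\mathbb R$ with $\chi_a(v)\ge0$ for all $a$. For large $t$, a lattice point $a$ nearest to $tv$ satisfies $\tau(tv-a)<\tau(a)$. Then $\chi_a(tv)\le-\tau(a)+\tau(tv-a)<0$, a contradiction. ∎

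**Lemma 3.4.** *Every non-empty compact invariant subset of $\mathcal L$ contains an affine function.*

*Proof.* Let $\nu$ be an invariant probability measure on this subset. The function $f:=\int h\,d\nu(h)$ is convex and has a character. By Lemma 3.3 there is a convex Lipschitz function $f'$ such that $F:=f+f'$ has a character $\psi$ that vanishes on $A$.

We claim that $\psi=0$. By convexity, $F(Tx)\le F(x)+\max_{\operatorname{spt}m}\psi$. Let $g\in\Gamma$, $x_n:=g^{-n}o$ and $j_n:=\lceil\log_2n\rceil$. By Lemma 3.2 the points $T^{j_n}x_n$ stay at bounded distance from $Ao$. As $F$ is Lipschitz and $A$-invariant, it is bounded on these points. On the other hand,
$$F(T^{j_n}x_n)\le F(o)-n\psi(g)+O(\log n).$$
Thus $\psi(g)\le0$ for all $g$, which proves the claim.

The sublevel sets of $F$ are now invariant and convex, so $F$ is constant by the minimality of $Y$. Since $f$ and $f'$ are convex, $f$ is affine. For finitely supported $\mu$, the function $h\mapsto\int h\,d\mu-h(\beta(\mu))$ is continuous and non-negative, and its $\nu$-integral is zero. Hence every $h$ in the support of $\nu$ is affine. ∎

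Let $\mathcal A\subset\mathcal L$ be the set of affine functions, and define
$$\Phi\colon Y\to\ell^\infty(\mathcal A),\qquad\Phi(y)(h):=h(y).$$
This map is 1-Lipschitz and sends $\beta(\mu)$ to the linear barycenter of $\Phi_*\mu$. It is equivariant for the action by affine isometries $(g\xi)(h):=\xi(g^{-1}\cdot h)+h(go)$. We put $\rho(x,y):=\|\Phi(x)-\Phi(y)\|$.

**Lemma 3.5.** *We have $\rho(o,y)/d(o,y)\to1$ as $y$ tends to infinity in $Y$.*

*Proof.* Suppose that $d(o,y_n)\to\infty$ and $\rho(o,y_n)\le s\,d(o,y_n)$ for some $s<1$. Let $\mathcal K$ be the set of all $h\in\mathcal L$ such that for each $x\in Y$ there is $x'\in Y$ with
$$d(x,x')\le1,\qquad\rho(x,x')\le s,\qquad h(x')\le h(x)-1.$$
This set is invariant, and it is closed since $Y$ is proper.

It contains every cluster point of the functions $d(\cdot,y_n)-d(o,y_n)$. Indeed, the point $x'_n:=\sigma_{xy_n}(1/d(x,y_n))$ is at distance 1 from $x$, it is closer to $y_n$ by 1, and $\rho(x,x_n')=\rho(x,y_n)/d(x,y_n)$ has upper limit at most $s$.

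By Lemma 3.4 there is an affine $h\in\mathcal K$. For this function $1\le h(x)-h(x')\le\rho(x,x')\le s$, which is absurd. ∎

### 3.3 Construction of the flat

By Lemma 3.5, preimages of bounded sets under $\Phi$ are bounded. So $Q:=\Phi(Y)$ is a closed convex set that contains $0$, and its closed bounded subsets are compact. By the minimality of $Y$, the set $Q$ has no proper non-empty closed convex invariant subset.

**Lemma 3.6.** *The set $Q$ is a finite-dimensional linear subspace, and $\Gamma$ acts on it cocompactly.*

*Proof.* Let $R:=\{v:Q+v\subset Q\}\subset Q$ be the recession cone. The linear space $V:=R\cap(-R)$ has compact balls, so it is finite-dimensional. Let $\bar Q$ and $\bar R$ be the images of $Q$ and $R$ in $\ell^\infty(\mathcal A)/V$. Then $\bar Q$ is again closed, convex and minimal, with compact closed bounded subsets. Its recession cone is $\bar R$, and $\bar R\cap(-\bar R)=\{0\}$.

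Suppose that $\bar R\ne\{0\}$. Let $U$ be the compact set of unit vectors in $\bar R$. Its closed convex hull is compact and is invariant under the linear part of the action. It does not contain $0$: otherwise $0$ would be one of its extreme points, and these lie in $U$ by Milman's theorem. By amenability, the linear part fixes some non-zero $v\in\bar R$. Then $\bar Q+v$ is an invariant subset of $\bar Q$, and so it equals $\bar Q$. This gives $-v\in\bar R$, a contradiction.

Thus $\bar Q$ contains no ray, and hence it is compact. By amenability and minimality it is a point. That is, $Q=V$.

Choose an inner product on $V$ that is invariant under all linear isometries of the norm. If the action is not cocompact, there are points $v_n$ with $|v_n|\to\infty$ and $|v_n-g0|\ge|v_n|-1/n$ for all $g\in\Gamma$. A cluster point $e$ of $v_n/|v_n|$ satisfies $\langle g0,e\rangle\le0$ for all $g$. Then the closed convex hull of the orbit of $0$ is a proper subset of $V$, which contradicts minimality. ∎

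*Proof of Theorem 3.1.* Let $V=Q$. Since $\Phi$ is proper, $\Gamma$ acts cocompactly on $Y$. Together with Lemma 3.5, this shows that for each $\varepsilon>0$ there is $c$ with
$$d(x,y)\le(1+\varepsilon)\rho(x,y)+c\qquad\text{for all }x,y\in Y.$$

Let $\mathcal S$ be the set of 1-Lipschitz maps $s\colon V\to Y$ with $\Phi\circ s=\mathrm{id}$. It is compact, and $\Gamma$ acts on it continuously by $(gs)(v):=g\,s(g^{-1}v)$. To see that it is non-empty, choose points $p(v)\in\Phi^{-1}(v)$ and put $s_n(v):=\sigma_{o\,p(nv)}(1/n)$. Then $s_n(v)$ lies in the compact set $\Phi^{-1}(v)$, and
$$d(s_n(v),s_n(w))\le\tfrac1n\,d(p(nv),p(nw))\le(1+\varepsilon)\|v-w\|+c/n.$$
So every pointwise cluster point of $(s_n)$ lies in $\mathcal S$.

Let $\nu$ be an invariant probability measure on $\mathcal S$. We define $s_\star(v)$ as the barycenter of the pushforward of $\nu$ under $s\mapsto s(v)$. The map $s_\star$ is 1-Lipschitz and equivariant, and $\Phi\circ s_\star=\mathrm{id}$. As $\Phi$ is 1-Lipschitz, $s_\star$ is an isometric embedding. ∎

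## 4 Normal forms in automatic groups

Let $G$ be an automatic group, $d$ its left-invariant word metric and $B(r)$ the ball of radius $r$ about the identity. For a word $w$ in the generators, $\bar w$ denotes the element it represents, and $w(t)$ the element represented by its prefix of length $t$. For $t\ge|w|$ we set $w(t)=\bar w$.

We use the following facts, cf. [E, Theorem 2.3.5, Lemma 2.3.9 and Theorem 2.5.1]. There are a regular language that contains exactly one word $w_g$ for each $g\in G$, and an integer $K$, such that
$$\big||w_g|-|w_h|\big|\le K\,d(g,h),\qquad d(w_g(t),w_h(t))\le K\,d(g,h)\tag{4.1}$$
for all $g,h\in G$ and $t\ge0$.

Fix a deterministic automaton for this language in which every state lies on an accepting path, and let $n$ be the number of states. Since normal forms are unique, we have:

**(U)** *Two different paths with the same initial state and the same final state represent different elements of $G$.*

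### 4.1 Central components

By a *component* we mean a strongly connected component of the automaton, and by a *loop* a closed path of positive length. A path visits each component during one interval of time. A component that contains a loop is *cyclic* if it is a simple directed cycle, and *branching* otherwise.

**Lemma 4.1.** *There is an integer $b$ such that at each state of a branching component there are two different loops of length $b$. No loop in a branching component represents an element whose centralizer has finite index.*

*Proof.* Let $p$ be a state of a branching component. Some state of this component has two outgoing edges within the component. Hence there are loops $y_1,y_2$ at $p$ neither of which is a prefix of the other. The loops $y_1y_2$ and $y_2y_1$ are different and have the same length. Taking powers, we obtain a length $b$ that works for all $p$.

Let $x$ be a loop at $p$ such that the centralizer of $\bar x$ has finite index. Then $\bar x$ commutes with $\bar y_1^{\,j}$ and $\bar y_2^{\,j}$ for some $j\ge1$. By (U), $xy_i^j=y_i^jx$ as words. So $y_1$ and $y_2$ are both prefixes of the infinite word $xxx\cdots$, a contradiction. ∎

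We call a component *central* if one of its loops represents an element whose centralizer has finite index. By Lemma 4.1, central components are cyclic. Choose one such element for each central component, and let $G_0$ be a normal subgroup of finite index that centralizes all of them.

Let $P$ be a common multiple of the lengths of the cyclic components. For a state $p$ of a cyclic component, let $c_p\in G$ be the element represented by the loop of length $P$ at $p$. The elements $c_p$ that belong to one component are conjugate. If $P$ is sufficiently divisible, then every $c_p$ lies in $G_0$, and $c_p$ lies in the center of $G_0$ whenever the component of $p$ is central.

Let $\mathcal V$ be the finite set of all conjugates of the elements $c_p$ with $p$ in a central component. It generates a normal subgroup $N$ of $G$ that is contained in the center of $G_0$. Replacing $P$ by a multiple, we may assume that $N$ is torsion-free.

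### 4.2 Central times

An integer $t\in[0,|w_g|]$ is a *central time* for $g$ if the state $p$ of $w_g$ at time $t$ lies in a central component. The *velocity* at time $t$ is then
$$\zeta:=w_g(t)\,c_p\,w_g(t)^{-1}\in\mathcal V.$$
It is constant while $w_g$ stays in the component.

Inserting the loop of length $P$ at time $t$ produces the normal form of $\zeta g$. By uniqueness of normal forms, different central components visited by $w_g$ have different velocities. So for each $\zeta\in\mathcal V$, the set $I_\zeta(g)$ of central times with velocity $\zeta$ is an interval, possibly empty. Let $J(g)\subset[0,|w_g|]$ be the set of non-central times.

**Lemma 4.2.** *There is a constant $C$ such that for all $g,h\in G$ and $\zeta\in\mathcal V$,*
$$|I_\zeta(g)\,\triangle\,I_\zeta(h)|\le C\,d(g,h),\qquad|J(g)\,\triangle\,J(h)|\le C\,d(g,h).$$

*Proof.* We may assume that $d(g,h)=1$. Put $k:=n|B(K)|$. We claim that every interval $[t_0,t_0+kP+K]$ contained in $I_\zeta(g)$ meets $I_\zeta(h)$.

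By (4.1), the times $t_0,t_0+P,\dots,t_0+kP$ do not exceed $|w_h|$. At two of them, say $t$ and $t+jP$, the state $q$ of $w_h$ is the same and the element $w_g(\cdot)^{-1}w_h(\cdot)\in B(K)$ is the same. As $w_g(t+jP)=\zeta^jw_g(t)$, it follows that
$$w_h(t+jP)=\zeta^jw_h(t).$$
So $w_h$ traverses a loop at $q$ that represents a conjugate of $\zeta^j$. Hence the component of $q$ is central, and the velocity $\zeta'$ of $w_h$ at time $t$ satisfies $\zeta'^{\,j}=\zeta^j$. Since $N$ is torsion-free abelian, $\zeta'=\zeta$. This proves the claim.

The set $I_\zeta(g)\setminus I_\zeta(h)$ is a union of at most two intervals, and by the claim each of them has at most $kP+K$ elements. This gives the first inequality. The second follows from the first and (4.1). ∎

We list the elements of $J(g)$ from the end: $t_0(g)>t_1(g)>\cdots$. If $t_j(g)$ exists, we write $p_j(g)$ for the state of $w_g$ at this time and put $y_j(g):=w_g(t_j(g))$.

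**Lemma 4.3.** *Let $j\ge0$. If $t_j(g)$ does not exist, then $g\in N\,B(j+nP)$. Otherwise*
$$g=z_j(g)\,y_j(g)\,f_j(g)\qquad\text{with }z_j(g)\in N,\quad f_j(g)\in B(j+nP),$$
*where the map $z_j$ takes at most $(2Cr+2)^{|\mathcal V|}$ values on any ball of radius $r$.*

*Proof.* Let $k_\zeta(g)$ be the number of complete loops of length $P$ that $w_g$ traverses during $I_\zeta(g)$. By Lemma 4.2 the function $k_\zeta$ is $C$-Lipschitz.

Deleting one such loop multiplies the represented element on the left by $\zeta^{-1}$. It does not change any velocity, since $N$ is abelian. Delete all these loops after time $t_j(g)$, and let $z_j(g)$ be the product of their velocities. At most $j+nP$ letters remain after time $t_j(g)$, and this gives the decomposition.

In the product $z_j(g)$, the exponent of $\zeta$ is either $0$ or $k_\zeta(g)$. On a ball of radius $r$ this leaves at most $2Cr+2$ possibilities for each $\zeta$. If $t_j(g)$ does not exist, delete all the loops and argue in the same way. ∎

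## 5 Proofs of the main results

We first treat the fixed point alternative.

*Proof of Theorem 1.1.* Let $\beta$ and $\sigma$ be as in Section 3. If (3.1) holds with $A$ trivial for some $S$ and $D$, then Theorem 3.1 provides the flat.

Otherwise, for each pair $i=(S,D)$ there is a point $x_i$ with $d(o,x_i)>D(1+\Delta_S(x_i))$. Let $c_i$ be the unit speed parametrization of $\sigma_{ox_i}$. Since $\sigma$ is conical and equivariant,
$$d(gc_i(t),c_i(t))\le d(go,o)+t/D\qquad\text{for all }g\in S.$$
As $S$ and $D$ increase, a subnet of $(c_i)$ converges to a geodesic ray $c$. It satisfies $d(gc(t),c(t))\le d(go,o)$ for all $g\in\Gamma$ and $t\ge0$. ∎

For Theorem 1.2 we need to control abelian subgroups. Barycenters were used to estimate translation lengths in a similar way in [AHPZ].

**Lemma 5.1.** *Let $G$ act on $X$ as in Theorem 1.2. There are bounds on the orders of the finite subgroups and on the ranks of the abelian subgroups of $G$. Every abelian subgroup $A$ is finitely generated, and $\tau$ extends to a norm on $A\otimes\mathbb R$.*

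*Proof.* The number $\kappa(r):=\sup_{x\in X}|\{g\in G:d(x,gx)\le r\}|$ is finite, because the action is proper and cocompact. By Theorem 2.1, a finite subgroup fixes a barycenter of the uniform measure on an orbit. So its order is at most $\kappa(0)$.

Cover $X$ by open balls of a fixed radius about the points $go$, $g\in G$. Non-empty intersections of these balls are closed under the bicombing, so they are contractible, and so is $X$. By the nerve theorem, the nerve of the cover is contractible. It is finite-dimensional, and $G$ acts on it with finite stabilizers. Its dimension therefore bounds the rank of every abelian subgroup.

Let $A$ be abelian, and let $\beta$ be an $A$-equivariant contracting barycenter map. For $a\in A$, the map
$$x\mapsto x':=\beta\Big(\frac1n\sum_{j=0}^{n-1}\delta_{a^jx}\Big)$$
is 1-Lipschitz and commutes with $A$. Hence it does not increase the displacement of any element of $A$. Moreover $d(x',ax')\le d(x,a^nx)/n$. Composing such maps, we find for every finite $F\subset A$ a point $x$ with $d(x,ax)\le\tau(a)+1$ for all $a\in F$. Thus at most $\kappa(r+1)$ elements of $A$ satisfy $\tau\le r$.

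Choose $\Lambda\cong\mathbb Z^k$ in $A$ such that $A/\Lambda$ is torsion. By the preceding bound, the seminorm $\tau$ on $\Lambda\otimes\mathbb R=A\otimes\mathbb R$ is a norm. Each coset of $\Lambda$ in $A$ contains an element on which $\tau$ is at most a fixed constant. So $\Lambda$ has finite index in $A$. ∎

*Proof of Theorem 1.2.* First let $H_0$ be a finitely generated amenable subgroup. Let $A_1$ be a maximal abelian subgroup of its centralizer in $G$, and put $\Gamma:=H_0A_1$. This group is amenable, and by Lemma 5.1 it has a finite generating set $S$. By maximality, the centralizer of $\Gamma$ in $G$ is $A_1$. Let $A\le A_1$ be torsion-free of finite index. We verify (3.1), using the $\Gamma$-equivariant $\beta$ and $\sigma$ of Section 3.

Put $r:=\Delta_S(o)+1$. Every $x$ is at uniformly bounded distance from some point $go$. If $\Delta_S(x)\le r$, then the tuple $(g^{-1}sg)_{s\in S}$ lies in a fixed finite set, and so $g$ lies in a fixed finite union of cosets $A_1g_i$. Hence there is $D$ such that $\Delta_S(x)\le r$ implies $d(x,Ao)<D$.

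Now suppose that $L:=d(x,Ao)=d(x,ao)\ge D$, where $a\in A$. The point $x':=\sigma_{ao,\,x}(D/L)$ has distance $D$ from $Ao$. Since $\Delta_S$ is convex and $A$-invariant,
$$r<\Delta_S(x')\le\Delta_S(o)+(D/L)\,\Delta_S(x).$$
So $L<D\Delta_S(x)$, and (3.1) follows.

By Theorem 3.1, $\Gamma$ acts properly and cocompactly on a flat, by isometries of some Euclidean structure. By Bieberbach's theorems, $\Gamma$ has a subgroup that is an extension of $\mathbb Z^k$ by a finite group, with index bounded in terms of $k$. The centralizer of the finite group in this subgroup is a central extension. In it all $q$-th powers are central, where $q$ is the order of the finite group. Lemma 5.1 bounds $k$ and $q$. So $\Gamma$, and hence $H_0$, has an abelian subgroup of index at most some $j$ that depends only on $G$.

An arbitrary amenable subgroup $H$ is an increasing union of finitely generated subgroups. Each of these has a finite, non-zero number of abelian subgroups of index at most $j$. By König's lemma, $H$ has an abelian subgroup of index at most $j$, and this subgroup is finitely generated by Lemma 5.1.

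We may therefore take $H_0=H$ above. Then $H$ acts properly on a flat by Euclidean isometries. By Bieberbach's theorem for discrete groups, it acts cocompactly on an invariant affine subspace. ∎

The last proof uses B. H. Neumann's lemma: if a group is a finite union of cosets of subgroups, then one of these subgroups has finite index, cf. [N].

*Proof of Theorem 1.3.* Let $G$ be amenable and automatic, with the notation of Section 4. Let $m$ be a right-invariant finitely additive probability measure on $G$. We show that the abelian subgroup $N$ has finite index.

Suppose that it does not. Then every coset of $N$ is a null set. By Lemma 4.3, for each $j$ the state $p_j(g)$ is defined outside a null set.

*Step 1: for each $j$ and each state $p$ of a branching component, the set $\Omega:=\{g:p_j(g)=p\}$ is null.*

By Lemma 4.1 there is, for each $r$, a set $W$ of $2^r$ loops of length $rb$ at $p$. For $g\in\Omega$ and $w\in W$ we put
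$$g^w:=z_j(g)\,y_j(g)\,\bar w=g\,f_j(g)^{-1}\bar w.$$
Then $d(g,g^w)\le\varrho:=j+nP+rb$.

Fix $g'\in G$. We count the pairs $(g,w)$ with $g^w=g'$. By Lemma 4.3 there are at most $(2C\varrho+2)^{|\mathcal V|}$ possibilities for $z_j(g)$. Each of them determines the element $y_j(g)\bar w$. This element is represented by a path from the initial state to $p$, namely a prefix of $w_g$ followed by $w$. By (U) the path is determined, and hence so are $w$ and $y_j(g)$. Finally, there are at most $|B(j+nP)|$ possibilities for $f_j(g)$.

Let $\phi(g,g')$ be the number of $w\in W$ with $g^w=g'$ if $g\in\Omega$, and zero otherwise. By right invariance,
$$2^r\,m(\Omega)=\sum_{x\in B(\varrho)}\int\phi(g,gx)\,dm(g)=\sum_{x\in B(\varrho)}\int\phi(g'x^{-1},g')\,dm(g')\le|B(j+nP)|\,(2C\varrho+2)^{|\mathcal V|}.$$
The right-hand side is polynomial in $r$. Thus $m(\Omega)=0$.

*Step 2: there is $\ell$ such that for every $R\ge1$ the set*
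$$\Omega_R:=\{g: p_\ell(g),\dots,p_{\ell+R}(g)\text{ exist and lie in one cyclic component}\}$$
*satisfies $m(\Omega_R)>3/4$.*

Let $a_j$ be the measure of the set of all $g$ for which $p_j(g)$ and $p_{j+1}(g)$ exist and lie in different components. A path changes its component fewer than $n$ times, so $\sum_ja_j\le n$. Choose $\ell$ with $\sum_{j\ge\ell}a_j<1/4$.

Outside a set of measure less than $1/4$, the states $p_\ell(g),\dots,p_{\ell+R}(g)$ exist and lie in one component. This component contains a loop, and by Step 1 it is cyclic for all $g$ outside a null set. This proves Step 2.

Note that for $g\in\Omega_R$ the component in question is not central, and the times $t_\ell(g),\dots,t_{\ell+R}(g)$ are consecutive integers.

*Step 3: a finite covering of $G$.*

For states $p,p'$ of non-central cyclic components, put
$$X_{p,p'}:=\{x\in G: c_p^{\,k}x=x\,c_{p'}^{\,k}\text{ for some }k\ge1\}.$$
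We claim that every $h\in G$ lies in $f^{-1}X_{p,p'}f'$ for some such $p,p'$ and some $f,f'\in B(\ell+nP)$.

Write $|h|$ for the word length of $h$ and put $E:=C|h|$. Choose $R$ larger than $E$ and larger than $P\,|B(K|h|+E)|$. By Step 2 there is $g$ such that both $g$ and $gh$ lie in $\Omega_R$. Let $p,y,z,f$ be the values of $p_\ell,y_\ell,z_\ell,f_\ell$ at $g$, and let $p',y',z',f'$ be their values at $gh$.

We have $|t_\ell(g)-t_\ell(gh)|\le E$. Indeed, if $t_\ell(g)>t_\ell(gh)+E$, then more than $\ell+E$ elements of $J(g)$ exceed $t_\ell(gh)$, whereas exactly $\ell$ elements of $J(gh)$ do. This contradicts Lemma 4.2, and the other case is symmetric.

For $0\le i\le R/P$ we have
$$w_g(t_\ell(g)-iP)=y\,c_p^{-i},\qquad w_{gh}(t_\ell(gh)-iP)=y'c_{p'}^{-i}.$$
By (4.1), all the elements $c_p^{\,i}\,y^{-1}y'\,c_{p'}^{-i}$ lie in $B(K|h|+E)$. Two of them coincide by the choice of $R$, and so $y^{-1}y'\in X_{p,p'}$.

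From $g=zyf$ and $gh=z'y'f'$ we get
$$f\,h\,f'^{-1}=(y^{-1}z^{-1}z'y)\,y^{-1}y'.$$
The first factor lies in $N$, so it commutes with $c_p\in G_0$. Hence $fhf'^{-1}\in X_{p,p'}$, as claimed.

*Conclusion.* Let $Z_p$ be the subgroup of all elements that commute with some positive power of $c_p$. Each non-empty set $X_{p,p'}$ is contained in one right coset of $Z_p$. By Step 3, $G$ is a finite union of cosets of conjugates of the groups $Z_p$, with $p$ in a non-central cyclic component.

By Neumann's lemma one of these groups $Z_p$ has finite index. It is then finitely generated, and so it centralizes a single positive power of $c_p$. This means that the component of $p$ is central, a contradiction. Hence $N$ has finite index in $G$. ∎
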